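\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}[section]
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Periodic operators with non-abelian gauge fields]{The absolute continuity problem for periodic non-abelian gauge fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spectrum of the Schr\"odinger operator $(D-A)^2+V$ with periodic Hermitian matrix coefficients. For scalar $A$ it is absolutely continuous, by theorems of Birman--Suslina and Sobolev, but for matrix valued $A$ there can be eigenvalues. Our first main result solves the problem in the plane: the spectrum is absolutely continuous for every $V$ if and only if the holomorphic vector bundle defined by $A$ is semistable. This gives a sharp flux threshold for the existence of eigenvalues and a sharp bound for their multiplicity. The second result shows that in a periodic planar waveguide the spectrum is absolutely continuous for all $A$ and $V$. In higher dimensions we obtain a sufficient condition without any smallness assumption. It covers mirror symmetric gauge fields with arbitrary potentials, and the three-dimensional Pauli operator with magnetic field and spin-orbit coupling. The proofs use large complex quasimomenta and a reduction to Cauchy--Riemann systems.
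\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec_intro}

The absolute continuity problem asks whether a periodic medium can trap a wave, or equivalently whether one of its spectral bands can degenerate to a point. For a scalar particle in periodic electric and magnetic potentials this does not happen. Here we treat particles with internal degrees of freedom, such as spin, for which the magnetic potential is replaced by a non-abelian gauge field. Our aim is to determine which gauge fields allow trapping.

Let $\Gamma$ be a lattice in $\R^d$, $d \geq 2$, and let $\T = \R^d/\Gamma$. A \emph{gauge field} is a $d$-tuple $A = (A_1,\ldots,A_d)$ of smooth $\Gamma$-periodic functions with values in the Hermitian $N \times N$ matrices. A \emph{potential} is a bounded measurable $\Gamma$-periodic function $V$ with values in the same space. We consider the self-adjoint operator
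\[
H_{A,V} = \sum_{j=1}^d P_j^2 + V, \qquad P_j = D_j - A_j, \quad D_j = -i\partial_j,
\]
on $L^2(\R^d;\C^N)$. It has no singular continuous spectrum, so the question is whether it has eigenvalues. An eigenvalue $\lambda$ corresponds to one or more constant band functions. Their number is the \emph{multiplicity} $m(\lambda)$, and $m(\lambda)/\abs{\T}$ is the jump of the integrated density of states at $\lambda$.

Thomas \cite{Th} proved that there are no eigenvalues when $A = 0$. His method also handles small $A$ and matrix potentials; see \cite{Su} for matrix potentials in a layer. Scalar magnetic potentials of arbitrary size were treated by Birman and Suslina \cite{BS1} for $d = 2$ and by Sobolev \cite{So} for all $d$. There are corresponding results for variable metrics in the plane \cite{Mo}, for planar waveguides \cite{SW}, \cite{SS}, and for the Dirac operator with electromagnetic potentials \cite{BS2}. Friedlander \cite{Fr} treated operators all of whose coefficients are mirror symmetric. We refer to \cite{Ku2} for a survey.

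The magnetic results rest on removing $A$ by solving a scalar $\overline{\partial}$ equation. This step has no general analogue for matrices, and Kuchment and Levendorski\u{\i} \cite{KL} relate the difficulty to holomorphic vector bundles on a torus. In fact the conclusion itself can fail. The sum of two Landau Hamiltonians with opposite fields is gauge equivalent to an operator $H_{A,0}$ with $N = 2$ (Example \ref{ex_landau}). A less obvious example is the chiral model of twisted bilayer graphene at a magic angle \cite{TKV}, \cite{BEWZ}, whose flat bands were interpreted in terms of vector bundles in \cite{PM}. We do not know of an earlier characterization of the gauge fields for which eigenvalues can occur.

We begin with the case $d = 2$, where we give such a characterization. Put
\[
Q = P_1 + iP_2, \qquad F = \partial_1 A_2 - \partial_2 A_1 - i[A_1,A_2].
\]
Thus $Q$ is a Cauchy--Riemann operator on the elliptic curve $\T = \C/\Gamma$, and $F$ is the curvature of $A$.

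\begin{definition}
Let $\mathcal{E}_A$ be the bundle $\T \times \C^N$ with the holomorphic structure whose local sections are the solutions of $Qu = 0$. It has degree zero. We write $\delta(A) \geq 0$ for the largest degree of a holomorphic subbundle of $\mathcal{E}_A$. The bundle is \emph{semistable} if $\delta(A) = 0$.
\end{definition}

\begin{thm} \label{thm_plane}
Let $A$ be a gauge field on $\R^2$. The following are equivalent:
\begin{enumerate}
\item[(a)] $H_{A,V}$ has purely absolutely continuous spectrum for every potential $V$.
\item[(b)] Zero is not an eigenvalue of $H_{A,-F}$.
\item[(c)] $\mathcal{E}_A$ is semistable.
\end{enumerate}
\end{thm}

That a subbundle of positive degree produces zero modes is the known mechanism behind \cite{AC} and the examples above. The new statement is that (c) implies (a): for no potential and no energy can an eigenvalue arise in the absence of such a subbundle. Line bundles are semistable, so the case $N = 1$ is the theorem of Birman and Suslina for smooth $A$.

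Theorem \ref{thm_plane} follows from a quantitative result.

\begin{thm} \label{thm_multiplicity}
Let $A$ be a gauge field on $\R^2$. For every potential $V$ and every $\lambda \in \R$,
\[
m(\lambda) \leq 2\delta(A) \leq \frac{1}{2\pi} \int_{\T} \tr \abs{F} \,dx.
\]
In particular, the spectrum of $H_{A,V}$ is purely absolutely continuous whenever
\[
\int_{\T} \tr\abs{F} \,dx < 4\pi.
\]
For every $N \geq 2$ and every positive value of $\delta(A)$ there is an example in which both inequalities are equalities. Hence the constant $4\pi$ is optimal.
\end{thm}

The answer is different in the presence of a boundary. A \emph{periodic waveguide} is a simply connected domain $\Omega \subset \R^2$ with smooth boundary which is invariant under a nonzero translation and lies in a strip parallel to that translation. In this setting $A$ is smooth up to the boundary, and $A$ and $V$ are invariant under the same translation.

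\begin{thm} \label{thm_waveguide}
In a periodic waveguide, with the Dirichlet condition or the Neumann condition $\nu \cdot Pu = 0$, the operator $H_{A,V}$ has purely absolutely continuous spectrum for all $N$, $A$ and $V$.
\end{thm}

For $N = 1$ this is contained in \cite{SS}. We next turn to higher dimensions, and write $\sigma = (\sigma_1,\sigma_2,\sigma_3)$ for the Pauli matrices.

\begin{thm} \label{thm_classes}
The spectrum of $H_{A,V}$ on $\R^d$ is purely absolutely continuous, for every potential $V$, in each of the following cases:
\begin{enumerate}
\item[(a)] The $x_1$-axis contains a nonzero vector of $\Gamma$, the function $A_1$ is odd in $x_1$, and $A_2,\ldots,A_d$ are even in $x_1$.
\item[(b)] $d = 3$, $N = 2$ and $A = a + \sigma \times E + \Psi\sigma$. Here $a$ and $E$ are smooth real periodic vector fields, $E$ has mean zero, and $\Psi$ is a smooth real periodic function.
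\end{enumerate}
\end{thm}

In contrast with \cite{Fr}, part (a) requires no symmetry of $V$. Part (b) with $E = -\frac12\nabla\Phi$ and $\Psi = 0$ applies to the Pauli operator with spin-orbit coupling,
\[
(D-a)^2 + \sigma \cdot \big(\nabla\Phi \times (D-a)\big) + V,
\]
for smooth periodic $a$ and $\Phi$ of any size. The matrix $V$ may include Zeeman and exchange terms.

Both parts are instances of one criterion, which involves the restrictions of $A$ to planes containing a lattice direction.

\begin{definition}
Let $\gamma \in \Gamma \setminus \{0\}$, $\ell = \abs{\gamma}$, $e = \gamma/\ell$ and $\kappa \in \R$. For $x \in \R^d$ and a unit vector $v \perp e$, consider the operator
\[
L_{x,v} = D_s + i(D_t + \kappa) - (v+ie) \cdot A(x + te + sv)
\]
on the cylinder $(\R/\ell\Z)_t \times \R_s$. We call $A$ \emph{regular} if there are $\gamma$, $\kappa$ and $c > 0$ such that
\begin{equation} \label{regular}
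\norm{L_{x,v} f}_{L^2} \geq c \norm{f}_{L^2}
\end{equation}
for all $x$, all $v$ and all smooth compactly supported $f$.
\end{definition}

\begin{thm} \label{thm_criterion}
If $A$ is regular, then $H_{A,V}$ has purely absolutely continuous spectrum for every potential $V$.
\end{thm}

The reduction to Cauchy--Riemann operators on planes is the scheme of \cite{So} and \cite{KL} in the scalar case. Matrix equations of the same type occur in inverse scattering for Yang--Mills potentials \cite{Es}. Our proof uses only the lower bound \eqref{regular} and does not conjugate $A$ away, which is why it applies to matrices. Every scalar gauge field is regular (Lemma \ref{lemma_scalar}), so Theorem \ref{thm_criterion} includes Sobolev's theorem for smooth $A$.

For $d \geq 3$ our results are partial: regularity is sufficient, and we do not claim that it is necessary. Eigenvalues occur in $\R^d$ for every even $d$, and in some straight tubes in $\R^3$ (Examples \ref{ex_even} and \ref{ex_tube}). We leave the following question open.

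\begin{question}
Can $H_{A,V}$ have an eigenvalue on $\R^d$ when $d \geq 3$ is odd?
\end{question}

The planar results are proved in three steps:
\begin{enumerate}
\item At a complex quasimomentum with large imaginary part $\tau$, write the eigenvalue equation as two Cauchy--Riemann systems coupled through the factors $e^{\pm 2i\tau x_2}$.
\item Let $\tau \to \infty$. The systems decouple, and the number of solutions is bounded in terms of holomorphic sections of a twist of $\mathcal{E}_A$.
\item Count these sections, by the Harder--Narasimhan filtration in the plane and by a reflection identity in a waveguide.
\end{enumerate}

Section \ref{sec_floquet} recalls the Floquet theory that we need and carries out the first two steps. Theorems \ref{thm_plane} and \ref{thm_multiplicity} are proved in Section \ref{sec_bundles}, and Theorem \ref{thm_waveguide} in Section \ref{sec_reflection}. The last two sections concern higher dimensions. Section \ref{sec_criterion} proves Theorem \ref{thm_criterion}, and Section \ref{sec_classes} contains the proof of Theorem \ref{thm_classes} and the remaining examples.

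\section{Complex quasimomenta} \label{sec_floquet}

For $k \in \C^d$, let
\[
H(k) = \sum_{j=1}^d (P_j + k_j)^2 + V
\]
act on $L^2(\T;\C^N)$ with domain $H^2$. The operator $H_{A,V}$ is the direct integral of the $H(k)$ over real $k$ in a cell of the dual lattice
\[
\Gamma^* = \{\eta \in \R^d \,;\, \eta \cdot \Gamma \subset 2\pi\Z\}.
\]
Since $H(k) - \lambda$ is a holomorphic Fredholm family, the dimension of its kernel takes its smallest value outside a proper analytic subset of $\C^d$. The multiplicity is therefore given by
\begin{equation} \label{mult}
m(\lambda) = \min_{k \in \C^d} \dim\ker (H(k) - \lambda).
\end{equation}
We use the following standard facts; see \cite{Th}, \cite{Ku1}, \cite{Ku2} and \cite{FS}.

\begin{prop} \label{prop_floquet}
The operator $H_{A,V}$, on $\R^d$ or in a periodic waveguide, has no singular continuous spectrum.
\begin{enumerate}
\item[(a)] On $\R^d$, a number $\lambda$ is an eigenvalue if and only if $m(\lambda) > 0$.
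\item[(b)] If $\lambda$ is an eigenvalue in a waveguide with period $\gamma$, then for every $\mu \in \C \setminus \{0\}$ the boundary value problem $(H_{A,V} - \lambda)u = 0$ has a nonzero solution $u \in H^2_{\rm loc}(\overline{\Omega})$ with $u(x+\gamma) = \mu u(x)$.
\end{enumerate}
\end{prop}

For the rest of this section let $d = 2$. With a view to waveguides, we allow $A$ to be merely Lipschitz. Since $[P_1,P_2] = iF$, we have
\begin{equation} \label{factor}
H(k) = (Q^* + k_1 - ik_2)(Q + k_1 + ik_2) + F + V.
\end{equation}
The operator $Q + \kappa : H^1(\T;\C^N) \to L^2(\T;\C^N)$ is a compact perturbation of $D_1 + iD_2$, and so it is Fredholm of index zero. Define
\[
n(A) = \min_{\kappa \in \C} \dim\ker(Q+\kappa).
\]
The minimum is attained for all $\kappa$ outside a discrete set.

A rotation of the coordinates multiplies $Q$ by a constant of modulus one. We may thus assume that $\Gamma$ contains a nonzero vector on the $x_1$-axis. Then there is $\tau_0 > 0$ such that $e^{i\tau x_2}$ is $\Gamma$-periodic for $\tau \in \tau_0\Z$.

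The next proposition is the main step. The factorization \eqref{factor} is used as in \cite{BS1}, and first order systems with oscillating coupling are familiar from planar inverse problems \cite{BU}, \cite{Bu}.

\begin{prop} \label{prop_decoupling}
Let $W$ be a bounded measurable matrix function on $\T$. There is $\zeta \in \C$ such that the equation
\begin{equation} \label{second_order}
(Q^* + \zeta)(Q+\zeta)u + Wu = 0
\end{equation}
has at most $2n(A)$ linearly independent solutions in $H^2(\T;\C^N)$.
\end{prop}

\begin{proof}
Write $n = n(A)$, and choose a real $\kappa$ with $\dim\ker(Q+\kappa) = n$. The index is zero, so also $\dim\ker(Q^*+\kappa) = n$. Let $\zeta = \kappa + i\tau$ with $\tau \in \tau_0\Z$. Then
\[
Q + \zeta = e^{-i\tau x_2}(Q+\kappa)e^{i\tau x_2}, \qquad Q^* + \zeta = e^{i\tau x_2}(Q^*+\kappa)e^{-i\tau x_2}.
\]
To a solution $u$ of \eqref{second_order} we associate the $H^1$ functions
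\[
f = e^{i\tau x_2} u, \qquad g = e^{-i\tau x_2}(Q+\zeta)u.
\]
The map $u \mapsto (f,g)$ is linear and injective, and
\begin{equation} \label{system}
(Q+\kappa) f = e^{2i\tau x_2} g, \qquad (Q^*+\kappa) g = -e^{-2i\tau x_2} W f.
\end{equation}

Suppose that the proposition is false. Then for every $\tau \in \tau_0\Z$ the system \eqref{system} has solutions $(f_\tau^j, g_\tau^j)$, $1 \leq j \leq 2n+1$, which are orthonormal in $L^2 \oplus L^2$. The right hand sides in \eqref{system} are bounded in $L^2$ uniformly in $\tau$. The operators on the left are elliptic and independent of $\tau$. Hence these solutions are bounded in $H^1 \oplus H^1$. Along a sequence $\tau \to \infty$ they converge, weakly in $H^1$ and strongly in $L^2$, to orthonormal pairs $(f^j,g^j)$.

For $\varphi \in L^2$ we have
\[
\langle e^{-2i\tau x_2} W f^j_\tau, \varphi \rangle = \langle e^{-2i\tau x_2} W f^j, \varphi \rangle + o(1),
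\]
and the right hand side tends to zero by the Riemann--Lebesgue lemma. In the same way $e^{2i\tau x_2} g^j_\tau$ tends weakly to zero. Passing to the limit in \eqref{system}, we obtain $2n+1$ orthonormal elements of $\ker(Q+\kappa) \oplus \ker(Q^*+\kappa)$. This space has dimension $2n$, which is a contradiction.
\end{proof}

\section{Holomorphic bundles} \label{sec_bundles}

In this section $d = 2$ and $A$ is smooth. We identify $n(A)$ with $\delta(A)$, estimate it by the flux, and prove Theorems \ref{thm_plane} and \ref{thm_multiplicity}. The two lemmas are standard in the theory of vector bundles (see \cite{At}, \cite{Ko}, \cite{LP}), and we include their short proofs.

Write $h^0(\mathcal{G})$ for the dimension of the space of holomorphic sections of a bundle $\mathcal{G}$ on the elliptic curve $\T$. The slope of a bundle is its degree divided by its rank, and a bundle is semistable if no subbundle has larger slope. We recall the following facts.
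\begin{itemize}
\item By the Riemann--Roch theorem and Serre duality, $h^0(\mathcal{G}) - h^0(\mathcal{G}^*) = \deg \mathcal{G}$.
\item Every bundle has a Harder--Narasimhan filtration by subbundles. Its successive quotients are semistable and have strictly decreasing slopes.
\item Semistability is preserved by duality and by tensoring with line bundles. A semistable bundle of negative degree has no nonzero sections.
\item If $\mathcal{G}$ is semistable of degree zero, then $h^0(\mathcal{G} \otimes \mathcal{L}) \neq 0$ for only finitely many line bundles $\mathcal{L}$ of degree zero. Indeed, $\mathcal{L}^{-1}$ must then be a Jordan--H\"older factor of $\mathcal{G}$.
\end{itemize}

\begin{lemma} \label{lemma_count}
One has $n(A) = \delta(A)$.
\end{lemma}

\begin{proof}
Let $\mathcal{L}_\kappa$ be the line bundle defined by the scalar operator $D_1 + iD_2 + \kappa$. As $\kappa$ runs through $\C$ we obtain every line bundle of degree zero, and
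\[
\dim\ker(Q+\kappa) = h^0(\mathcal{E}_A \otimes \mathcal{L}_\kappa).
\]
If $\mathcal{F}$ is a subbundle of $\mathcal{E}_A$, this number is at least $h^0(\mathcal{F} \otimes \mathcal{L}_\kappa) \geq \deg\mathcal{F}$. Thus $n(A) \geq \delta(A)$.

Conversely, let $\mathcal{G}_1,\ldots,\mathcal{G}_r$ be the quotients in the Harder--Narasimhan filtration of $\mathcal{E}_A$. By the facts above we can choose $\kappa$ so that $h^0(\mathcal{G}_j \otimes \mathcal{L}_\kappa) = \max(\deg\mathcal{G}_j, 0)$ for all $j$. It follows that
\[
n(A) \leq \sum_{j} h^0(\mathcal{G}_j \otimes \mathcal{L}_\kappa) = \sum_{\deg\mathcal{G}_j > 0} \deg\mathcal{G}_j.
\]
Since the slopes decrease, the last sum is the degree of one of the subbundles in the filtration, or is zero. It is therefore at most $\delta(A)$.
\end{proof}

\begin{lemma} \label{lemma_flux}
One has $4\pi\delta(A) \leq \int_{\T} \tr\abs{F}\,dx$.
\end{lemma}

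\begin{proof}
Let $\mathcal{F}$ be a holomorphic subbundle and let $\Pi(x)$ be the orthogonal projection onto its fiber. The operators $\beta_j = (1-\Pi)P_j\Pi$ are multiplications by matrices. Since $Q$ preserves the sections of $\mathcal{F}$, we have $\beta_2 = i\beta_1$. The curvature of the induced connection on $\mathcal{F}$ is
\[
-i[\Pi P_1 \Pi, \Pi P_2 \Pi] = \Pi F \Pi + i(\beta_1^*\beta_2 - \beta_2^*\beta_1) = \Pi F \Pi - 2\beta_1^*\beta_1.
\]
By the Chern--Weil formula,
\[
2\pi\deg\mathcal{F} \leq \int_{\T} \tr(\Pi F \Pi)\,dx \leq \frac12 \int_{\T} \tr(\abs{F} + F)\,dx.
\]
Finally, $\tr F = \partial_1 \tr A_2 - \partial_2 \tr A_1$ has integral zero.
\end{proof}

\begin{example} \label{ex_landau}
Let $\mathcal{L}$ be a Hermitian line bundle of degree $n \geq 1$ on $\T$, with a connection of constant curvature $B = 2\pi n/\abs{\T}$. The bundle $\mathcal{L} \oplus \mathcal{L}^{-1}$ has degree zero, so it is trivial as a smooth bundle. In a global unitary frame its connection is given by a gauge field $A$ with $N = 2$. The curvature has eigenvalues $\pm B$, and hence $\int_{\T} \tr\abs{F}\,dx = 4\pi n$.

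For real $k$ and $V = 0$, the operator $H(k)$ is the sum of two Landau Hamiltonians on the torus. Each has the eigenvalue $B$ with multiplicity $n$. Thus $m(B) = 2n$. Examples with $N > 2$ are obtained by adding trivial summands.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm_multiplicity}]
Apply Proposition \ref{prop_decoupling} with $W = F + V - \lambda$. By \eqref{factor}, the kernel of $H(k) - \lambda$ at $k = (\zeta,0)$ has dimension at most $2n(A)$. The two inequalities now follow from \eqref{mult} and Lemmas \ref{lemma_count} and \ref{lemma_flux}. If the integral is less than $4\pi$, then the integer $\delta(A)$ vanishes, and the spectrum is absolutely continuous by Proposition \ref{prop_floquet}. In Example \ref{ex_landau} the two ends of the chain of inequalities both equal $2n$, which proves the last assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_plane}]
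It is clear that (a) implies (b). For $V = -F$, formula \eqref{factor} shows that $\ker H(k)$ contains $\ker(Q + k_1 + ik_2)$ for every $k$. Thus $m(0) \geq n(A) = \delta(A)$, and (b) implies (c). Theorem \ref{thm_multiplicity} and Proposition \ref{prop_floquet} show that (c) implies (a).
\end{proof}

\begin{remark}
Fix $A$ and introduce a real coupling constant $\alpha$. Choose $\kappa$ so that $D_1 + iD_2 + \kappa$ is invertible. By the analytic Fredholm theorem, $n(\alpha A) = 0$ outside a discrete set of $\alpha$. Outside this set, which does not depend on $V$, the operator $H_{\alpha A,V}$ has no eigenvalues.
\end{remark}

\section{Reflections and waveguides} \label{sec_reflection}

A waveguide can be doubled to a torus on which the gauge field is mirror symmetric. We will show that this symmetry forces $n(A) = 0$. The estimate is stated in a Hilbert space, since it is needed again in Section \ref{sec_classes}. It combines a reflection argument, in the spirit of \cite{Fr}, with a convex weight estimate of the type used in \cite{AN}.

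\begin{prop} \label{prop_reflection}
Let $S$ be a self-adjoint operator on a separable Hilbert space $X$. Let $B(t)$, $\abs{t} \leq a$, be a norm continuous family of bounded self-adjoint operators with $B(-t) = B(t)$ and $\norm{B(t)} \leq b$. If
\[
w \in H^1((-a,a);X) \cap L^2((-a,a);\mathrm{Dom}\,S), \qquad w(-a) = -w(a),
\]
then
\[
\norm{w}_{L^2} \leq C \norm{w' - Sw - Bw}_{L^2},
\]
where $C$ depends only on $a$ and $b$.
\end{prop}

\begin{proof}
Put $f = w' - Sw - Bw$. Since $S + B(t)$ is self-adjoint and even in $t$,
\[
\frac{d}{dt} \langle w(t), w(-t) \rangle = \langle f(t), w(-t) \rangle - \langle w(t), f(-t) \rangle.
\]
We integrate over $(0,a)$ and use $w(-a) = -w(a)$. The two boundary terms have the same sign, and we get
\begin{equation} \label{traces}
\norm{w(0)}^2 + \norm{w(a)}^2 \leq \norm{f}_{L^2} \norm{w}_{L^2}.
\end{equation}

Next we estimate $w$ by these traces. Consider first a scalar equation $y' - \mu y = g$ on $(0,a)$, with $\mu \in \R$. For $K > 0$, the functions $Y = e^{Kt^2/2} y$ and $G = e^{Kt^2/2} g$ satisfy
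\[
Y' - (\mu + Kt) Y = G.
\]
Fix $t$. If $\mu + Kt \geq 0$, we solve for $Y(t)$ starting from the endpoint $a$, and use that
\[
\int_t^s (\mu + Kr)\,dr \geq \tfrac12 K(s-t)^2 \quad \text{for } s \geq t.
\]
If $\mu + Kt < 0$, we start from the endpoint $0$, and use that
\[
\int_s^t (\mu + Kr)\,dr \leq -\tfrac12 K(t-s)^2 \quad \text{for } s \leq t.
\]
In both cases
\[
\abs{Y(t)} \leq \abs{Y(0)} + \abs{Y(a)} + \int_0^a e^{-K(t-s)^2/2} \abs{G(s)}\,ds.
\]
Young's inequality gives
\begin{equation} \label{convex}
\norm{Y}_{L^2(0,a)}^2 \leq 3a\big(\abs{Y(0)}^2 + \abs{Y(a)}^2\big) + \frac{6\pi}{K} \norm{G}_{L^2(0,a)}^2.
\end{equation}

The constants do not depend on $\mu$. Representing $S$ as a multiplication operator and integrating, we see that \eqref{convex} holds for the $X$-valued functions
\[
Y = e^{Kt^2/2} w, \qquad G = e^{Kt^2/2}(f + Bw).
\]
If $K = 24\pi b^2 + 1$, the term containing $Bw$ can be absorbed on the left. The interval $(-a,0)$ is treated in the same way, after replacing $t$ by $-t$ and $S$ by $-S$. Together with \eqref{traces} this yields
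\[
\norm{w}_{L^2}^2 \leq C \big( \norm{f}_{L^2}^2 + \norm{f}_{L^2}\norm{w}_{L^2} \big),
\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_waveguide}]
Suppose that $\lambda$ is an eigenvalue. We first straighten the waveguide, as in \cite{SW} and \cite{SS}. The quotient of $\overline{\Omega}$ by the translation $\gamma$ is a compact annulus with smooth boundary. Hence there are $\ell > 0$ and a conformal diffeomorphism
\[
\phi : \R \times [0,1] \to \overline{\Omega}, \qquad \phi(x_1+\ell,x_2) = \phi(x) + \gamma,
\]
which is smooth up to the boundary. Replace $A$ by its pullback as a one-form. By conformal invariance the eigenvalue equation becomes
\begin{equation} \label{strip}
(P_1^2 + P_2^2 + W_0)u = 0, \qquad W_0 = \abs{\phi'}^2 (V \circ \phi - \lambda),
\end{equation}
with a boundary condition of the same type as before.

Let $U$ solve $\partial_2 U = iA_2 U$ with $U(x_1,0) = I$. It is smooth, unitary and $\ell$-periodic in $x_1$. After conjugating by $U$ we may assume that $A_2 = 0$, so that the boundary condition is $u = 0$ or $\partial_2 u = 0$.

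Extend $A_1$ and $W_0$ to functions on $\R^2$ which are even and $2$-periodic in $x_2$. Then $A$ is Lipschitz and periodic for the lattice $\ell\Z \times 2\Z$, and $F = -\partial_2 A_1$ is bounded. Extend solutions of \eqref{strip} by odd reflection in the Dirichlet case and by even reflection in the Neumann case. The extensions are in $H^2_{\rm loc}(\R^2)$, are $2$-periodic in $x_2$, and solve \eqref{strip}.

For $\zeta \in \C$, take the solution $u$ given by Proposition \ref{prop_floquet}(b) with $\mu = e^{i\zeta\ell}$. Then $e^{-i\zeta x_1} u$ is a nonzero periodic solution of \eqref{second_order} with $W = F + W_0$. Since $\zeta$ is arbitrary, Proposition \ref{prop_decoupling} implies that $n(A) > 0$.

In particular there is a periodic $h \neq 0$ with $(Q + i\pi/2)h = 0$. The function $w = e^{i\pi x_2/2} h$ satisfies
\[
Qw = \partial_2 w + (D_1 - A_1) w = 0, \qquad w(x_1,-1) = -w(x_1,1).
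\]
Apply Proposition \ref{prop_reflection} with $t = x_2$, $X = L^2(\R/\ell\Z;\C^N)$, $S = -D_1$ and $B = A_1$. It gives $w = 0$, a contradiction.
\end{proof}

\section{Higher dimensions: localization in frequency} \label{sec_criterion}

We now let $d \geq 2$ and prove Theorem \ref{thm_criterion}. It is a consequence of the following lower bound, in which all norms are taken in $L^2(\T;\C^N)$.

\begin{prop} \label{prop_thomas}
Suppose that \eqref{regular} holds, and put
\[
H_\tau = \sum_{j=1}^d \big(P_j + (\kappa + i\tau)e_j\big)^2,
\]
where $e_j$ are the components of $e$. For all sufficiently large $\tau$,
\[
\norm{H_\tau u} \geq c\tau \norm{u}, \qquad u \in H^2(\T;\C^N).
\]
\end{prop}

Replacing $A$ by $A - \kappa e$, we assume for the rest of the section that $\kappa = 0$. The first lemma transfers \eqref{regular} from the cylinders to the torus.

\begin{lemma} \label{lemma_torus}
For every unit vector $v \perp e$, every $r \in \R$ and every $u \in C^\infty(\T;\C^N)$,
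\[
\norm{((v+ie) \cdot P - r) u} \geq c \norm{u}.
\]
\end{lemma}

\begin{proof}
Let $g = ((v+ie) \cdot P - r)u$, and fix a nonzero $\psi \in C_c^\infty(\R)$. For $R > 0$ put
\[
f(t,s) = \psi(s/R)\, e^{-irs}\, u(x + te + sv).
\]
Then
\[
L_{x,v} f = e^{-irs} \big( \psi(s/R)\, g - iR^{-1} \psi'(s/R)\, u \big)(x + te + sv).
\]
Apply \eqref{regular} and take the $L^2$ norm with respect to $x \in \T$. By translation invariance of the measure on $\T$,
\[
c \norm{\psi}_{L^2} \norm{u} \leq \norm{\psi}_{L^2} \norm{g} + R^{-1} \norm{\psi'}_{L^2} \norm{u}.
\]
It remains to let $R \to \infty$.
\end{proof}

Expanding the squares, we have
\begin{equation} \label{expansion}
H_\tau = p(D) - 2A \cdot (D + i\tau e) + W, \qquad p(\xi) = \abs{\xi}^2 - \tau^2 + 2i\tau\, e \cdot \xi,
\end{equation}
where $W$ is smooth and independent of $\tau$. The symbol $p$ vanishes on the sphere
\[
\Sigma = \{\tau v \,;\, v \perp e,\ \abs{v} = 1\}.
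\]
Moreover, for an absolute constant $c_0 > 0$,
\begin{equation} \label{symbol}
\abs{p(\xi)} \geq c_0 (\abs{\xi} + \tau) \dist(\xi,\Sigma).
\end{equation}
To see this, note that $\dist(\xi,\Sigma) \leq 2\abs{e \cdot \xi} + \big|\abs{\xi} - \tau\big|$. The second term is controlled by the real part of $p$. The first is controlled by the imaginary part if $\abs{\xi} \leq 2\tau$, and is at most $4(\abs{\xi} - \tau)$ otherwise.

We will localize to balls of radius $\rho = \tau^{1/4}$ in frequency. They are small enough for $p$ to be almost linear on them, and large enough for the cutoffs to almost commute with $A$.

\begin{lemma} \label{lemma_ball}
For all sufficiently large $\tau$ the following holds. If the Fourier coefficients of $w$ are supported in a ball of radius $\rho$, then
\[
\norm{H_\tau w} \geq \tfrac32 c\tau \norm{w}.
\]
\end{lemma}

\begin{proof}
Suppose first that the center of the ball is at distance at least $2\rho$ from $\Sigma$. By \eqref{expansion} and \eqref{symbol},
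\[
\norm{H_\tau w} \geq (c_0\rho - C) \norm{(\abs{D} + \tau) w},
\]
which is more than required.

Otherwise the ball lies within distance $3\rho$ of a point $\tau v \in \Sigma$. We rewrite \eqref{expansion} as
\[
H_\tau = 2\tau \big( (v+ie) \cdot P - \tau \big) + \abs{D - \tau v}^2 - 2A \cdot (D - \tau v) + W.
\]
Applied to $w$, the last three terms have norm at most $C\rho^2\norm{w}$. Lemma \ref{lemma_torus} with $r = \tau$ now gives $\norm{H_\tau w} \geq (2c\tau - C\tau^{1/2})\norm{w}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_thomas}]
By density we may assume that $u$ is smooth. Choose a real $\chi \in C_c^\infty(\R^d)$, supported in the unit ball, with $\int \chi^2 = 1$. For $\eta \in \R^d$ define the Fourier multiplier
\[
\chi_\eta(D) = \rho^{-d/2} \chi((D - \eta)/\rho).
\]
Then $\int \norm{\chi_\eta(D) w}^2 \,d\eta = \norm{w}^2$ for every $w \in L^2$.

For $\omega \in \Gamma^*$ we have
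\[
[\chi_\eta(D), e^{i\omega \cdot x}] = e^{i\omega \cdot x}\big(\chi_\eta(D+\omega) - \chi_\eta(D)\big)
\]
and
\[
\int \abs{\chi_\eta(\xi+\omega) - \chi_\eta(\xi)}^2 \,d\eta \leq C\rho^{-2}\abs{\omega}^2.
\]
Expanding a smooth matrix function $M$ in a Fourier series and using Minkowski's inequality, we obtain
\[
\Big( \int \norm{[\chi_\eta(D), M] w}^2 \,d\eta \Big)^{1/2} \leq C_M \rho^{-1} \norm{w}.
\]

Apply Lemma \ref{lemma_ball} to $\chi_\eta(D) u$ and take the $L^2$ norm in $\eta$. The last estimate, with $M = A_j$ and $M = W$, gives
\[
\tfrac32 c\tau \norm{u} \leq \norm{H_\tau u} + C\rho^{-1} \big( \norm{Du} + \tau\norm{u} \big).
\]
Finally, the identity $\mathrm{Re}\,\langle H_\tau u, u \rangle = \sum_j \norm{P_j u}^2 - \tau^2\norm{u}^2$ implies that
\[
\norm{Du} \leq C\big(\tau\norm{u} + \tau^{-1}\norm{H_\tau u}\big).
\]
Since $\rho \to \infty$, the error terms can be absorbed for large $\tau$.
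\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_criterion}]
If $\lambda$ is an eigenvalue, then by Proposition \ref{prop_floquet} there is, for every $\tau$, a function $u \neq 0$ with $H_\tau u = (\lambda - V)u$. This contradicts Proposition \ref{prop_thomas} when $\tau$ is large.
\end{proof}

\section{Higher dimensions: regular gauge fields} \label{sec_classes}

It remains to verify \eqref{regular} for the gauge fields in Theorem \ref{thm_classes}. We begin with scalar vector potentials, which we must allow to be complex. The choice of a long lattice vector in the proof is Sobolev's idea \cite{So}.

\begin{lemma} \label{lemma_scalar}
Suppose that finitely many smooth $\Gamma$-periodic vector fields $b : \R^d \to \C^d$ have the same mean $b_0$, and that $b_0 \in \R^d$. Then there are $\gamma$, $\kappa$ and $c > 0$ such that \eqref{regular} holds with each of these fields in place of $A$.
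\end{lemma}

\begin{proof}
Let $\gamma_1,\ldots,\gamma_d$ be a basis of $\Gamma$. For a large integer $q$, put
\[
\gamma = \gamma_1 + q\gamma_2 + \cdots + q^{d-1}\gamma_d,
\]
so that $\ell \leq Cq^{d-1}$. If $\eta \in \Gamma^* \setminus \{0\}$ is orthogonal to $\gamma$, then the first nonzero integer among the $\eta \cdot \gamma_j/2\pi$ is divisible by $q$. Hence $\abs{\eta} \geq q/C$.

Write $b = b_0 + b' + b''$, where $b'$ contains the nonzero frequencies orthogonal to $\gamma$ and $b''$ contains the frequencies not orthogonal to $\gamma$. Since $b$ is smooth, $\sup\abs{b'}$ decays faster than any power of $q$. We can thus fix $q$ so that, for each of the given fields and every $\theta = v + ie$,
\[
\sup \abs{\theta \cdot b'} \leq \frac{\pi}{2\ell}.
\]

The frequencies of $b''$ satisfy $\abs{\theta \cdot \eta} \geq \abs{e \cdot \eta} \geq 2\pi/\ell$. Therefore
\[
\varphi(x) = \sum_{\eta \cdot \gamma \neq 0} \frac{\theta \cdot \widehat{b}(\eta)}{\theta \cdot \eta}\, e^{i\eta \cdot x}
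\]
is smooth, periodic and bounded uniformly in $v$, and it solves $\theta \cdot D\varphi = \theta \cdot b''$. Take $\kappa = e \cdot b_0 + \pi/\ell$. With all functions evaluated at $x + te + sv$, we get
\[
e^{-\varphi} L_{x,v}\, e^{\varphi} = D_s - v \cdot b_0 + i(D_t + \pi/\ell) - \theta \cdot b'.
\]
The constant coefficient part is bounded below by $\pi/\ell$, because $D_t$ has spectrum $(2\pi/\ell)\Z$. The right hand side is thus bounded below by $\pi/2\ell$. Since $\varphi$ is uniformly bounded, \eqref{regular} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_classes}]
By Theorem \ref{thm_criterion} it is enough to show that $A$ is regular.

(a) Let $\gamma$ be a nonzero lattice vector on the positive $x_1$-axis, and let $\kappa = \pi/\ell$. After a translation in $t$ we may assume that the base point satisfies $x_1 = 0$. Below, $A$ is evaluated at $x + te + sv$.

Let $U(t,s)$ be the unitary solution of
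\[
\partial_t U = iA_1 U, \qquad U(0,s) = I.
\]
It is even in $t$, since $A_1$ is odd. Also $U(t+\ell,s) = U(t,s)U(\ell,s)$, and taking $t = -\ell/2$ shows that $U(\ell,s) = I$. So $U$ is $\ell$-periodic. The Hermitian matrix
\[
B = U^*(v \cdot A)U + iU^*\partial_s U
\]
is even in $t$. Both $B$ and $\partial_t B$ are bounded uniformly in $x$ and $v$.

Given $f$, put $w = e^{i\kappa t} U^* f$. Then $w(-\ell/2,s) = -w(\ell/2,s)$ and
\[
e^{i\kappa t} U^* L_{x,v} f = \partial_t w + D_s w - Bw.
\]
Proposition \ref{prop_reflection}, with $X = L^2(\R;\C^N)$, $S = -D_s$ and $a = \ell/2$, gives \eqref{regular}.

(b) The fields $a + iE$ and $a - iE$ have the same real mean. Choose $\gamma$ and $\kappa$ for them by Lemma \ref{lemma_scalar}. Let $\theta = v + ie$ and $\nu = v \times e$. We have $v \times \theta = i\nu$, $e \times \theta = -\nu$ and $\nu \times \theta = -i\theta$, and so
\[
E \times \theta = i(\theta \cdot E)\nu - i(\nu \cdot E)\theta.
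\]
Since $\theta \cdot (\sigma \times E) = \sigma \cdot (E \times \theta)$, it follows that
\[
\theta \cdot A = \theta \cdot a + i(\theta \cdot E)\,\sigma \cdot \nu + (\Psi - i\nu \cdot E)\,\sigma \cdot \theta.
\]

The frame $(v,e,\nu)$ is orthonormal and positively oriented. Hence there is an orthonormal basis of $\C^2$, independent of $t$ and $s$, in which
\[
\sigma \cdot \nu = \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad \sigma \cdot \theta = \begin{pmatrix} 0 & 2 \\ 0 & 0 \end{pmatrix}.
\]
In this basis
\[
L_{x,v} = \begin{pmatrix} L^+ & -2(\Psi - i\nu \cdot E) \\ 0 & L^- \end{pmatrix},
\]
where $L^{\pm}$ are the scalar operators associated with $a \pm iE$. If $L_{x,v} f = g$, then Lemma \ref{lemma_scalar} gives first $\norm{f_2} \leq C\norm{g_2}$ and then $\norm{f_1} \leq C(\norm{g_1} + \norm{f_2})$. The constants are independent of $x$ and $v$, so \eqref{regular} holds.
\end{proof}

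We close with two elementary variants of Example \ref{ex_landau}. They show that some hypothesis on $A$ is needed in Theorem \ref{thm_criterion} in every even dimension, and that Theorem \ref{thm_waveguide} does not extend to all tubes in $\R^3$.

\begin{example} \label{ex_even}
Let $d$ be even. Take a Hermitian line bundle on $\T$ with a connection whose curvature is a constant nondegenerate two-form. Add a Hermitian bundle with a unitary connection so that the sum is smoothly trivial. In a global unitary frame we obtain a gauge field $A$. One direct summand of $H_{A,0}$ is a Landau Hamiltonian with nondegenerate field, and this has pure point spectrum.
\end{example}

\begin{example} \label{ex_tube}
Consider the tube $\R \times \{1 < r < 2\} \subset \R^3$, with cylindrical coordinates $(t,r,\vartheta)$ and the Dirichlet condition. Pull back the connection of Example \ref{ex_landau}, for the lattice $\Z \times 2\pi\Z$, under the map $(t,r,\varthe) \mapsto (t,\vartheta)$. Up to a gauge transformation and a translation in $t$, one summand of $H_{A,0}$ is
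\[
D_t^2 - r^{-1}\partial_r r \partial_r + r^{-2}(D_\vartheta - Bt)^2.
\]
In each angular mode the last term tends to infinity as $\abs{t} \to \infty$. This summand therefore has pure point spectrum.
\end{example}

\begin{thebibliography}{BEWZ}

\bibitem[AN]{AN} S. Agmon, L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967), 207--229.

\bibitem[AC]{AC} Y. Aharonov, A. Casher, \emph{Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field}, Phys. Rev. A \textbf{19} (1979), 2461--2462.

\bibitem[At]{At} M. F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. \textbf{7} (1957), 414--452.

\bibitem[BEWZ]{BEWZ} S. Becker, M. Embree, J. Wittsten, M. Zworski, \emph{Mathematics of magic angles in a model of twisted bilayer graphene}, Probab. Math. Phys. \textbf{3} (2022), 69--103.

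\bibitem[BS1]{BS1} M. Sh. Birman, T. A. Suslina, \emph{Two-dimensional periodic magnetic Hamiltonian is absolutely continuous}, St. Petersburg Math. J. \textbf{9} (1998), 21--32.

\bibitem[BS2]{BS2} M. Sh. Birman, T. A. Suslina, \emph{The periodic Dirac operator is absolutely continuous}, Integral Equations Operator Theory \textbf{34} (1999), 377--395.

\bibitem[BU]{BU} R. M. Brown, G. Uhlmann, \emph{Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions}, Comm. Partial Differential Equations \textbf{22} (1997), 1009--1027.

\bibitem[Bu]{Bu} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. \textbf{16} (2008), 19--33.

\bibitem[Es]{Es} G. Eskin, \emph{Global uniqueness in the inverse scattering problem for the Schr\"odinger operator with external Yang--Mills potentials}, Comm. Math. Phys. \textbf{222} (2001), 503--531.

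\bibitem[FS]{FS} N. Filonov, A. V. Sobolev, \emph{Absence of the singular continuous component in spectra of analytic direct integrals}, J. Math. Sci. \textbf{136} (2006), 3826--3831.

\bibitem[Fr]{Fr} L. Friedlander, \emph{On the spectrum of a class of second order periodic elliptic differential operators}, Comm. Math. Phys. \textbf{229} (2002), 49--55.

\bibitem[Ko]{Ko} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem[Ku1]{Ku1} P. Kuchment, \emph{Floquet theory for partial differential equations}, Birkh\"auser, 1993.

\bibitem[Ku2]{Ku2} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. \textbf{53} (2016), 343--414.

\bibitem[KL]{KL} P. Kuchment, S. Levendorski\u{\i}, \emph{On the structure of spectra of periodic elliptic operators}, Trans. Amer. Math. Soc. \textbf{354} (2002), 537--569; see also arXiv:math-ph/9810002.

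\bibitem[LP]{LP} J. Le Potier, \emph{Lectures on vector bundles}, Cambridge University Press, 1997.

\bibitem[Mo]{Mo} A. Morame, \emph{Absence of singular spectrum for a perturbation of a two-dimensional Laplace--Beltrami operator with periodic electromagnetic potential}, J. Phys. A \textbf{31} (1998), 7593--7601.

\bibitem[PM]{PM} F. K. Popov, A. Milekhin, \emph{Hidden wave function of twisted bilayer graphene: the flat band as a Landau level}, Phys. Rev. B \textbf{103} (2021), 155150.

\bibitem[So]{So} A. V. Sobolev, \emph{Absolute continuity of the periodic magnetic Schr\"odinger operator}, Invent. Math. \textbf{137} (1999), 85--112.

\bibitem[SW]{SW} A. V. Sobolev, J. Walthoe, \emph{Absolute continuity in periodic waveguides}, Proc. London Math. Soc. \textbf{85} (2002), 717--741.

\bibitem[Su]{Su} T. A. Suslina, \emph{On the absence of eigenvalues of a periodic matrix Schr\"odinger operator in a layer}, Russ. J. Math. Phys. \textbf{8} (2001), 463--486.

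\bibitem[SS]{SS} T. A. Suslina, R. G. Shterenberg, \emph{Absolute continuity of the spectrum of the magnetic Schr\"odinger operator with a metric in a two-dimensional periodic waveguide}, St. Petersburg Math. J. \textbf{14} (2003), 305--343.

\bibitem[TKV]{TKV} G. Tarnopolsky, A. J. Kruchkov, A. Vishwanath, \emph{Origin of magic angles in twisted bilayer graphene}, Phys. Rev. Lett. \textbf{122} (2019), 106405.

\bibitem[Th]{Th} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.

\end{thebibliography}

\end{document}
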